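\documentclass[11pt]{amsart}

\usepackage{mathptmx,amsmath,amssymb,amsthm,hyperref}
\usepackage{fullpage}

\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Flat}{Flat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\vol}{vol}

\newcommand{\bfC}{\mathbf C}
\newcommand{\bfF}{\mathbf F}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfQ}{\mathbf Q}
\newcommand{\bfR}{\mathbf R}
\newcommand{\bfZ}{\mathbf Z}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
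\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\title{Integral characteristic numbers of flat bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The characteristic numbers of flat bundles with semisimple structure group $G$ are recorded by the image of the homology of the discrete group $G^\delta$ in the homology of $BG$. Milnor computed this image with rational and with finite coefficients. With integer coefficients, the Friedlander--Milnor conjecture predicts that every class not excluded by Chern--Weil theory comes from a flat bundle. We prove this prediction in all degrees for the special linear, special unitary and symplectic groups and for the isometry groups of real hyperbolic spaces. For an arbitrary connected linear semisimple group we prove it away from the torsion primes of the compact form. The main step is to realize Hirzebruch's proportionality principle with constant one.
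\end{abstract}

\maketitle

\section{Introduction}

Given a Lie group $G$, write $G^\delta$ for the same group with the discrete topology. Flat principal $G$--bundles are classified by maps to $BG^\delta$, and forgetting the connection gives a map $\eta\colon BG^\delta\to BG$. The group
\[ \Flat_i(G)=\eta_*H_i(BG^\delta;\bfZ)\subset H_i(BG;\bfZ) \]
records the characteristic numbers of flat $G$--bundles over oriented $i$--cycles, that is, over compact oriented pseudomanifolds. Its study goes back to Milnor \cite{M58} and Wood \cite{Wood}, whose work shows that flat $\SL(2,\bfR)$-- and $\PSL(2,\bfR)$--bundles over surfaces realize every integer as an Euler number.

Suppose that $G$ is connected, linear and semisimple. Let $K$ be a maximal compact subgroup, so that $BG\simeq BK$, and let $U\supset K$ be a maximal compact subgroup of the complexification of $G$. Denote by $I$ the ideal of $H^*(BK;\bfQ)$ generated by the image of $H^{>0}(BU;\bfQ)$. By Chern--Weil theory, $\Flat_i(G)$ lies in the group of \emph{admissible classes}
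\[ \Adm_i(G)=\{x\in H_i(BG;\bfZ) : \pair{c}{x}=0 \text{ for all } c\in I \text{ of degree } i\}. \]
In \cite{M83}, Milnor showed that $\Flat_i(G)$ has finite index in $\Adm_i(G)$ and that $\eta_*$ is onto with finite coefficients. These results leave open whether the two groups are equal. The Friedlander--Milnor conjecture (see \cite{Fr,M83}), which asserts that $\eta$ is an isomorphism on mod $p$ homology for all primes $p$, predicts that they are. Indeed, it makes $H_*(BG,BG^\delta;\bfZ)$ a rational vector space, and the cokernel of $\eta_*$ embeds in this group. The conjecture is known in low degrees and in a stable range for several families of classical groups (see Suslin \cite{Suslin}, Karoubi \cite{Karoubi} and Sah \cite{Sah}), but it is open in general. Outside such ranges, we know of no earlier general result on the index beyond its finiteness.

The classical source of flat bundles with non-zero characteristic numbers is a torsion-free cocompact lattice $\Lambda<G$. Put $X=G/K$, let $X_u=U/K$ be the compact dual, and let $j\colon X_u\to BK$ classify the bundle $U\to X_u$. By Hirzebruch's proportionality principle \cite{Hirz}, the characteristic numbers of $\Lambda\backslash X$ are those of $X_u$ multiplied by a constant. For arithmetic lattices this constant involves special values of $L$--functions \cite{Harder}, and their numerators bring in irregular primes. For $\Sp(12,\bfZ)$ and its subgroups, for instance, the corresponding constant contains the factor $\zeta(-11)=691/32760$. One might suspect that such primes divide the characteristic numbers of all flat bundles, which would refute the Friedlander--Milnor conjecture. Our first result shows that they do not.

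\begin{theorem}\label{theorem:dual}
Suppose that $\rank G=\rank K$ and put $n=\dim X$. Then $j_*[X_u]\in\Flat_n(G)$. That is, some flat $G$--bundle over an oriented $n$--cycle has exactly the same characteristic numbers as the compact dual.
\end{theorem}

From this we deduce the predicted equality in all degrees, for all groups, and at all but a few primes. A prime $p$ is a \emph{torsion prime} of $U$ if $H_*(U;\bfZ)$ has $p$--torsion. These are the prime divisors of $\abs{\pi_1(U)}$, together with $2$ if $U$ has a factor not of type $A$ or $C$, with $3$ if it has a factor of type $F_4$ or $E_6,E_7,E_8$, and with $5$ if it has a factor of type $E_8$ (see \cite{B61}).

\begin{theorem}\label{theorem:main}
Let $G$ be a connected linear semisimple Lie group. For every $i$, each prime dividing the index $[\Adm_i(G):\Flat_i(G)]$ is a torsion prime of $U$.
\end{theorem}

\noindent The groups $\SU(N)$ and $\Sp(N)$ have no torsion primes, so for their real forms the answer is complete.

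\begin{cor}\label{cor:classical}
We have $\Flat_*(G)=\Adm_*(G)$ for $G=\SL(N,\bfR)$, $\SL(N,\mathbb H)$, $\SU(a,b)$, $\Sp(2g,\bfR)$ and $\Sp(a,b)$. In the last three cases $j_*$ maps $H_*(X_u;\bfZ)$ isomorphically onto $\Flat_*(G)$, and so $H_*(X_u;\bfZ)$ is a direct summand of $H_*(BG^\delta;\bfZ)$.
\end{cor}

For example, for every $g$ there is a flat $\Sp(2g,\bfR)$--bundle over a cycle of dimension $g(g+1)$ with Chern number $c_1c_2\cdots c_g=1$. For the isometry groups of real hyperbolic spaces, a separate argument handles the torsion prime $2$.

\begin{theorem}\label{theorem:hyperbolic}
For every $n\geq2$ we have $\Flat_*(\SO_0(n,1))=\Adm_*(\SO_0(n,1))$. If $n$ is even, then every integer is the Euler number of a flat $\SO_0(n,1)$--bundle over an oriented $n$--cycle.
\end{theorem}

For even $n$, the volume of a representation into $\SO_0(n,1)$ is $\pm\frac12\vol(S^n)$ times its Euler number (see Bucher--Burger--Iozzi \cite{BBI}). Theorem \ref{theorem:hyperbolic} says that, over cycles, the integrality of this normalized volume cannot be improved to any divisibility.

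The proof of Theorem \ref{theorem:dual} does not remove the irregular primes from the volume formula. It spreads them over many factors instead. If all Euler numbers of flat $G$--bundles are divisible by $a$, then $a^r$ divides the Euler characteristic of every torsion-free cocompact lattice in $G^r$. We fix one algebraic group and let its field of definition run up a cyclotomic $\bfZ_p$--tower. By the theorem of Ferrero--Washington \cite{FW}, the resulting proportionality constants have $p$--adic valuation at most a constant times $\log r$. Passing to large powers to absorb an error term is the familiar tensor power trick. Arithmetic groups with many archimedean factors have been used before to study a single factor, for instance by Borel--Yang \cite{BY} and by Bader--Glasner--Gorfine--Sauer \cite{BGGS}.

\section{Background}

\subsection{Notation}

The letter $G$ always denotes the identity component of the real points of a connected semisimple algebraic group over $\bfR$, and $K,U,X,X_u,j,I$ are as in the introduction. We call $G$ \emph{algebraically simply connected} if $U$ is simply connected. Homology has integer coefficients unless we say otherwise, and $\chi$ is the Euler characteristic. For each prime $p$ we fix an embedding $\overline\bfQ\subset\overline\bfQ_p$ and write $v_p$ for the valuation with $v_p(p)=1$. Dirichlet characters, and their products, are taken to be primitive. The quadratic characters of conductors $4$ and $5$ are $\varepsilon_4$ and $\varepsilon_5$.

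Let $k$ be a totally real field and $d\geq2$ an integer. Put $L_{k,d}(s)=\zeta_k(s)$ if $d$ is even and $L_{k,d}(s)=\zeta_{k(\sqrt{-1})}(s)/\zeta_k(s)$ if $d$ is odd. Then
\[ Z_d(k)=2^{-[k:\bfQ]}\abs{L_{k,d}(1-d)} \]
is a non-zero rational number. For a finite place $v$ of $k$, the residue field is $\bfF_v$ and its order is $q_v$.

\subsection{Number theoretic preliminaries}

Fix a prime $p$, and let $\omega$ be the Teichm\"uller character (so $\omega=\varepsilon_4$ if $p=2$). Let $\bfQ_{[t]}$ be the layer of degree $p^t$ in the cyclotomic $\bfZ_p$--extension of $\bfQ$. A Dirichlet character is \emph{of the first kind} if its conductor is not divisible by $p^2$ (by $8$ if $p=2$). It is \emph{of the second kind} if it is a character of some $\Gal(\bfQ_{[t]}/\bfQ)$. The following statement combines Iwasawa's construction of $p$--adic $L$--functions with the vanishing of the $\mu$--invariant \cite{FW}; see \cite[Thms 5.11 and 7.10, Lemma 7.12, \S7.5]{Wash}.

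\begin{theorem}[Iwasawa, Ferrero--Washington]\label{theorem:FW}
Let $\theta$ be an even character of the first kind with values in $\bfZ_p$. There are $u\in1+2p\bfZ_p$ and a function $F_\theta(T)$ with the following properties.
\begin{enumerate}
\item If $\psi$ is of the second kind, $d\geq2$ and $\xi=\theta\psi\omega^{-d}$, then
\[ \tfrac12\left(1-\xi(p)p^{d-1}\right)L(1-d,\xi)=F_\theta(\zeta_\psi u^{1-d}-1), \]
where $\zeta_\psi$ is a root of unity of the same order as $\psi$.
\item If $\theta\neq1$, then $F_\theta$ lies in $\bfZ_p[[T]]$ and is not divisible by $p$. If $\theta=1$, the same is true of $\left(1-\frac{u}{1+T}\right)F_\theta$.
\end{enumerate}
\end{theorem}

\noindent Since $d\geq 2$, the Euler factor in (1) is a $p$--adic unit. We will use the totally real fields
\[ k_0=\bfQ(\sqrt5),\qquad k_t=k_0\bfQ_{[t]}. \]
As $\sqrt5\notin\bfQ_{[t]}$, we have $[k_t:k_0]=p^t$.

\begin{lemma}\label{lemma:tower}
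For each $d\geq2$ there is a constant $C=C(p,d)$ such that $v_p(Z_d(k_t))\leq C(t+1)$ for all $t\geq0$.
\end{lemma}

\begin{proof}
Factoring the $L$--function of the abelian field $k_t$ gives
\[ Z_d(k_t)=\pm\prod_{\alpha}\prod_{\psi}\tfrac12L(1-d,\alpha\psi), \]
where $\alpha\in\{\varepsilon_4^d,\varepsilon_5\varepsilon_4^d\}$ and $\psi$ runs over the characters of $\Gal(\bfQ_{[t]}/\bfQ)$. No factor vanishes. Fix $\alpha$. The character $\theta=\alpha\omega^d$ is even, of the first kind, and has values in $\bfZ_p$. Let $F$ be the power series in Theorem \ref{theorem:FW}(2), and let $\lambda$ be the index of its first unit coefficient.

Suppose that $\psi$ has order $p^s$, with $\varphi(p^s)>\max(\lambda,1)$. Then $T=\zeta_\psi u^{1-d}-1$ has valuation $1/\varphi(p^s)$, and therefore $v_p(F(T))=\lambda/\varphi(p^s)$. When $\theta=1$, dividing by the integral element $1-u/(1+T)$ can only lower the valuation. The $\varphi(p^s)$ characters of order $p^s$ thus contribute at most $\lambda$ in total. The finitely many remaining characters contribute a bounded amount. Summing over $s\leq t$ and over the two choices of $\alpha$ proves the lemma.
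\end{proof}

\begin{lemma}\label{lemma:two}
For every $i\geq1$ we have $v_2(Z_{2i}(k_0))=-3-v_2(i)$.
\end{lemma}

\begin{proof}
Up to sign, $Z_{2i}(k_0)$ is the product of $\frac12\zeta(1-2i)=-B_{2i}/4i$ and $\frac12L(1-2i,\varepsilon_5)$. The first factor has valuation $-3-v_2(i)$ by the von Staudt--Clausen theorem. Apply Theorem \ref{theorem:FW} with $p=2$, $\theta=\varepsilon_5$ and $\psi=1$. It shows that the second factor is $2$--integral and that its residue modulo $2$ does not depend on $i$. For $i=1$ this factor is $-1/5$, a unit.
\end{proof}

\subsection{The volume formula}\label{section:volume}

Fix an irreducible root system, with Weyl group $W$ and degrees $d_1,\dots,d_\rho$. Let $\mathcal G$ be the simply connected quasi-split group over $\bfQ$ with this root system which is split if $-1\in W$, and which otherwise is the outer form split by $\bfQ(\sqrt{-1})$. Complex conjugation acts on the Dynkin diagram of the compact real form by the opposition involution. Hence the inner forms of $\mathcal G$ over $\bfR$ are the inner forms of the compact group, which are the real forms with $\rank G=\rank K$.

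Let $\bfG$ be an inner form of $\mathcal G$ over a totally real field $k$. Assume that $\bfG$ is compact at some real place and non-compact at another. Let $Y$ be the symmetric space of $\bfG(k\otimes\bfR)$ and $Y_u$ its compact dual. Choose parahoric subgroups $P_v<\bfG(k_v)$ whose product is open in the finite adelic group and which are hyperspecial outside a finite set $S$. Then $\Lambda=\bfG(k)\cap\prod_vP_v$ is a cocompact lattice in $\bfG(k\otimes\bfR)$. We need the following form of Prasad's formula (compare \cite{Gross,Harder}).

\begin{proposition}\label{proposition:volume}
If $\Lambda'<\Lambda$ is torsion-free of finite index, then
\begin{equation}\label{equation:volume}
\abs{\chi(\Lambda'\backslash Y)}=\chi(Y_u)\,[\Lambda:\Lambda']\prod_{i=1}^\rho Z_{d_i}(k)\prod_{v\in S}\frac{A_v}{B_v}.
\end{equation}
Here $A_v$ and $B_v$ are positive integers prime to $q_v$, and $A_v$ divides $\prod_i(q_v^{2d_i}-1)$.
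\end{proposition}

\begin{proof}
Let $\mu$ be the covolume of $\Lambda$ for the Haar measure normalized so that the compact real form has volume one. By proportionality, $\abs{\chi(\Lambda'\backslash Y)}=\chi(Y_u)[\Lambda:\Lambda']\mu$; see \cite[\S4]{BP}. Let $D_k$ be the discriminant of $k$, let $\mathfrak f$ be the relative discriminant of $k(\sqrt{-1})/k$, and put $\sigma=\sum_{d_i\text{ odd}}(2d_i-1)$. The Tamagawa number of $\bfG$ is one, so \cite[Thm 3.7]{Prasad} reads
\[ \mu=D_k^{\dim\bfG/2}\N(\mathfrak f)^{\sigma/2}\left(\prod_i\frac{(d_i-1)!}{(2\pi)^{d_i}}\right)^{[k:\bfQ]}\prod_v\frac{q_v^{(\dim M_v+\dim\mathcal M_v)/2}}{\abs{M_v(\bfF_v)}}. \]
Here $M_v$ is the reductive quotient of $P_v$, and $\mathcal M_v$ is that of a special parahoric subgroup of $\mathcal G(k_v)$, which is hyperspecial whenever possible.

For every $v$, the number $q_v^{\dim\mathcal M_v}/\abs{\mathcal M_v(\bfF_v)}$ is the Euler factor of $\prod_iL_{k,d_i}(d_i)$ at $v$. Let $A_v$ and $B_v$ be the parts of $\abs{\mathcal M_v(\bfF_v)}$ and $\abs{M_v(\bfF_v)}$ prime to $q_v$. Then $A_v$ is a product of terms $q_v^{d_i}\pm1$, over some of the indices $i$. The groups $M_v$ and $\mathcal M_v$ have the same absolute rank. The order of a connected reductive group over $\bfF_v$ contains $q_v$ to the power $\frac12(\dim-\rank)$. It follows that the local factor of $\mu$ at $v$ is $A_v/B_v$ times the Euler factor, and $A_v=B_v$ for $v\notin S$.

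Finally, the functional equation gives
\[ Z_d(k)=\left(D_k\N(\mathfrak f)^{\epsilon}\right)^{d-1/2}\left(\frac{(d-1)!}{(2\pi)^d}\right)^{[k:\bfQ]}L_{k,d}(d), \]
where $\epsilon\in\{0,1\}$ is the parity of $d$. Since $\sum_i(2d_i-1)=\dim\bfG$, we obtain \eqref{equation:volume}.
\end{proof}

\subsection{Flat and admissible classes}

A homomorphism of Lie groups sends flat classes to flat classes, and a cross product of flat classes is flat. We record three further properties.

\begin{lemma}\label{lemma:flat}
The graded group $\Flat_*(G)$ has the following properties.
\begin{enumerate}
\item It contains every torsion class of $H_*(BG)$.
\item It is closed under cap product with $H^*(BG;\bfZ)$.
\item If $x\in\Adm_i(G)$ and $y\in\Flat_i(G)$ agree on a set of classes spanning $H^*(BK;\bfQ)/I$ in degree $i$, then $x\in\Flat_i(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is due to Milnor. A class killed by $N$ is the Bockstein of a class with $\bfZ/N$ coefficients, and the latter lifts to $BG^\delta$ by \cite[Thm 1]{M83}. Part (2) is the identity $b\cap\eta_*y=\eta_*(\eta^*b\cap y)$. In (3), the difference $x-y$ pairs to zero with all rational classes. It is therefore torsion, and (1) applies.
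\end{proof}

The next statement is due to Borel \cite[\S\S26, 30]{B53}. The second assertion also uses that the torsion primes of a connected subgroup of maximal rank are among those of $U$ (see \cite{B61} and \cite[\S2]{Steinberg}).

\begin{theorem}[Borel]\label{theorem:Borel}
Suppose that $\rank G=\rank K$. Then $j^*\colon H^*(BK;\bfQ)\to H^*(X_u;\bfQ)$ is onto with kernel $I$. If $p$ is not a torsion prime of $U$, then $BK$ and $X_u$ have no $p$--torsion in homology, and $j^*$ is onto with $\bfZ_{(p)}$ coefficients.
\end{theorem}

\section{Proof of Theorem \ref{theorem:dual}}

We first construct the lattices.

\begin{proposition}\label{proposition:lattices}
Let $G$ be non-compact, absolutely almost simple and algebraically simply connected, with $\rank G=\rank K$. Let $p$ be a prime. There is a constant $C$ such that, for every $t\geq0$ and $r=p^t$, the group $G^r$ contains a torsion-free cocompact lattice $\Lambda_t$ with $\chi(\Lambda_t\backslash X^r)\neq0$ and
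\[ v_p\left(\chi(\Lambda_t\backslash X^r)\right)\leq r\,v_p(\chi(X_u))+C(t+1). \]
\end{proposition}

\begin{proof}
Both $G$ and $U$ are inner forms over $\bfR$ of the group $\mathcal G$ of \S\ref{section:volume}. For a connected algebraic group over a number field, the first Galois cohomology set maps onto the product of the cohomology sets at the real places \cite[Prop.~6.17]{PR}. Applying this to the adjoint group of $\mathcal G$, we obtain an inner form $\bfG$ of $\mathcal G$ over $k_0$ which is $G$ at one real place and $U$ at the other. Choose a finite set $\Sigma$ of rational primes such that $\bfG$ extends to a reductive group scheme over $\mathcal O_{k_0}[1/\Sigma]$. Choose a prime $\ell\geq7$ with $\ell\notin\Sigma$ and $\ell\neq p$. These choices do not depend on $t$.

Now regard $\bfG$ as a group over $k=k_t$, so that $\bfG(k\otimes\bfR)=G^r\times U^r$. Let $S$ be the set of places of $k$ above $\Sigma$. Take $P_v=\bfG(\mathcal O_v)$ for $v\notin S$, take any parahoric subgroup $P_v$ for $v\in S$, and form $\Lambda$ as in \S\ref{section:volume}. Pick a place $w$ above $\ell$, and let $\Lambda_t$ be the kernel of $\Lambda\to\bfG(\bfF_w)$. As $\ell$ is odd and unramified in $k$, the group $\Lambda_t$ is torsion-free. It projects isomorphically to a cocompact lattice in $G^r$.

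We bound the $p$--adic valuation of each factor in \eqref{equation:volume}. The first factor is $\chi(X_u)^r$, and the factors $Z_{d_i}(k)$ are handled by Lemma \ref{lemma:tower}. The integers $B_v$ can only lower the valuation. Each $A_v$ divides $\prod_i(q_v^{2d_i}-1)$, and $[\Lambda:\Lambda_t]$ divides a power of $\ell$ times $\prod_i(q_w^{2d_i}-1)$. If $v$ lies above $p$, then $q_v^{2d_i}-1$ is prime to $p$. If $v$ lies above a prime $l\neq p$, then $q_v=l^f$ with $f\mid2p^t$, and hence
\[ v_p(q_v^{2d_i}-1)\leq v_p\left(l^{4d_ip^t}-1\right)\leq t+C', \]
where $C'$ depends only on $l$, $p$ and $d_i$. Every rational prime is finitely decomposed in the cyclotomic $\bfZ_p$--extension, so $\abs S$ is bounded independently of $t$. Adding these estimates gives the proposition.
\end{proof}

We now prove Theorem \ref{theorem:dual}. Assume first that $G$ is as in Proposition \ref{proposition:lattices}. The tangent bundles of $X$ and $X_u$ are associated to the same $n$--dimensional representation of $K$. Orient it, and let $e\in H^n(BK;\bfZ)$ be its Euler class, so that
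\[ \pair{e}{j_*[X_u]}=\chi(X_u)>0. \]
Let $a\geq0$ be the generator of the subgroup $\pair{e}{\Flat_n(G)}$ of $\bfZ$. We claim that $a$ divides $\chi(X_u)$.

Fix a prime $p$ and an integer $t\geq 0$. Put $r=p^t$ and $M=\Lambda_t\backslash X^r$. This is a closed oriented aspherical manifold, and its tangent bundle splits as $E_1\oplus\dots\oplus E_r$ according to the factors of $X^r$. The $i$th projection $\Lambda_t\to G$ defines a flat $G$--bundle over $M$, and $E_i$ is associated to the reduction of this bundle to $K$. Thus the Euler class $e_i$ of $E_i$ is the pullback of $e$ under a map $M\to BG$ which factors through $\eta$. In particular, $e_i$ takes values in $a\bfZ$ on $H_n(M)$. By the universal coefficient theorem there is $b_i\in H^n(M;\bfZ)$ such that $e_i-ab_i$ is torsion. Therefore
\[ \chi(M)=\pair{e_1\cup\dots\cup e_r}{[M]}=a^r\pair{b_1\cup\dots\cup b_r}{[M]}\in a^r\bfZ. \]
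Since $\chi(M)\neq0$, we have $a\neq0$. Proposition \ref{proposition:lattices} now gives
\[ v_p(a)\leq v_p(\chi(X_u))+\frac{C(t+1)}{p^t}. \]
Letting $t\to\infty$ shows that $v_p(a)\leq v_p(\chi(X_u))$. As $p$ was arbitrary, the claim follows.

By the claim there is $y\in\Flat_n(G)$ with $\pair ey=\chi(X_u)$. Theorem \ref{theorem:Borel} shows that $j_*[X_u]$ is admissible and that $e$ spans $H^*(BK;\bfQ)/I$ in degree $n$. Hence $j_*[X_u]$ is flat by Lemma \ref{lemma:flat}(3).

For general $G$ with $\rank G=\rank K$, the algebraically simply connected cover $\widetilde G$ is a product of absolutely almost simple groups $G_1,\dots,G_s$, each satisfying the same rank condition. The maximal compact subgroup of $\widetilde G$ contains the center of $\widetilde U$, so $X_u$ is the product of the compact duals of the $G_i$. Compact factors contribute a point. The class $j_*[X_u]$ is then the image under $\widetilde G\to G$ of a cross product of flat classes, and so it is flat. \qed

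\section{Proof of Theorem \ref{theorem:main}}

Fix a prime $p$ which is not a torsion prime of $U$, and indicate tensor product with $\bfZ_{(p)}$ by a subscript $(p)$. We must show that
\begin{equation}\label{equation:goal}
\Adm_*(G)_{(p)}=\Flat_*(G)_{(p)}.
\end{equation}

Suppose first that $\rank G=\rank K$, and let $x\in\Adm_i(G)$. By Theorem \ref{theorem:Borel}, the homomorphism $\pair{\cdot}{x}\colon H^i(BK;\bfZ_{(p)})\to\bfZ_{(p)}$ factors through the surjection $j^*$ onto $H^i(X_u;\bfZ_{(p)})$. It is therefore given by a class $z\in H_i(X_u)_{(p)}$, and $x=j_*z$ in the torsion-free group $H_i(BK)_{(p)}$. By Poincar\'e duality and the surjectivity of $j^*$, we may write $z=j^*b\cap[X_u]$ with $b\in H^{n-i}(BK;\bfZ_{(p)})$. Then
\[ x=j_*\left(j^*b\cap[X_u]\right)=b\cap j_*[X_u], \]
which lies in $\Flat_i(G)_{(p)}$ by Theorem \ref{theorem:dual} and Lemma \ref{lemma:flat}(2). This proves \eqref{equation:goal} in the equal rank case. It also shows that both sides equal $j_*H_*(X_u)_{(p)}$ in this case.

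The remaining groups are reduced to this case by a transfer.

\begin{lemma}\label{lemma:transfer}
Let $H<G$ be a semisimple subgroup, with maximal compact subgroup $K_H<K$ and compact form $U_H<U$. Suppose that $H^*(BU;\bfQ)\to H^*(BU_H;\bfQ)$ is onto and that $p$ does not divide $\chi(K/K_H)$. If \eqref{equation:goal} holds for $H$, then it holds for $G$.
\end{lemma}

\begin{proof}
The map $\pi\colon BK_H\to BK$ is an oriented bundle with fiber $K/K_H$. Let $\tau^*\colon H^*(BK_H)\to H^*(BK)$ be multiplication by the vertical Euler class followed by integration along the fiber, and let $\tau_*$ be the corresponding transfer on homology. Then $\tau^*$ is linear over $H^*(BK)$, and $\pi_*\tau_*$ is multiplication by $\chi(K/K_H)$.

Let $x\in\Adm_*(G)$. By hypothesis, the ideal $I$ for $H$ is spanned by classes $\pi^*c\cup b$, with $c$ in the ideal $I$ for $G$. We have $\pair{\pi^*c\cup b}{\tau_*x}=\pair{c\cup\tau^*b}{x}=0$. Thus $\tau_*x$ is admissible for $H$, and so it lies in $\Flat_*(H)_{(p)}$. Applying $\pi_*$ gives $x\in\Flat_*(G)_{(p)}$.
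\end{proof}

Now let $G$ be arbitrary. As $p$ does not divide $\abs{\pi_1(U)}$, the algebraically simply connected cover of $G$ has degree prime to $p$. It induces an isomorphism on the $\bfZ_{(p)}$--homology of classifying spaces, which identifies the admissible classes. We may therefore assume that $G$ is algebraically simply connected. Modulo torsion, the K\"unneth formula identifies $\Adm_*(G_1\times G_2)$ with $\Adm_*(G_1)\otimes\Adm_*(G_2)$. By Lemma \ref{lemma:flat}(1), we may then assume that $G$ is almost simple. When $\rank K<\rank G$, the classification leaves three cases.

\emph{Case 1: $G$ is complex, or is one of $\SL(2m+1,\bfR)$, $\SL(m,\mathbb H)$, $\Spin(2m+1,1)$, $E_{6(-26)}$.} Here $H^*(BU;\bfQ)\to H^*(BK;\bfQ)$ is onto. Every admissible class of positive degree is torsion, and hence flat.

\emph{Case 2: $G=\SL(2m,\bfR)$.} The ideal $I$ is generated by the Pontryagin classes, so $H^*(BK;\bfQ)/I$ is spanned by $1$ and the Euler class of the standard representation. By \cite{M58} there is a flat $\SL(2,\bfR)$--bundle of Euler number one over a surface. The product of $m$ copies is a flat $\SL(2m,\bfR)$--bundle of Euler number one, and Lemma \ref{lemma:flat}(3) applies.

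\emph{Case 3: $G=\Spin(2a+1,2b+1)$ with $a\geq b\geq1$ and $a+b\geq3$, or $G=E_{6(6)}$.} For the spin group, $p$ is odd. We take $H=\Spin(2a+1,2b)$, for which $K/K_H=S^{2b}$. For $E_{6(6)}$ we have $p\geq5$. We take $H=F_{4(4)}$, for which $K=\Sp(4)/\{\pm1\}$, $K_H=\Sp(3)\cdot\Sp(1)$ and $\chi(K/K_H)=4$. In both situations $\rank H=\rank K_H$, the prime $p$ is not a torsion prime of $U_H$, and $H^*(BU;\bfQ)\to H^*(BU_H;\bfQ)$ is onto. Lemma \ref{lemma:transfer} completes the proof of Theorem \ref{theorem:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:classical}]
For these groups $U$ has no torsion primes, which gives the first assertion. In the last three cases $\rank G=\rank K$, and we saw above that $\Flat_*(G)$ and $j_*H_*(X_u)$ agree at every prime. By Theorem \ref{theorem:Borel}, the group $H_*(X_u)$ is free and $j_*$ is injective. Hence $\eta_*$ maps $H_*(BG^\delta)$ onto a free abelian group isomorphic to $H_*(X_u)$, and this surjection splits.
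\end{proof}

\section{Proof of Theorem \ref{theorem:hyperbolic}}

Let $G=\SO_0(n,1)$, so that $K=\SO(n)$ and $X_u=S^n$. If $n$ is odd, then $I$ contains every class of positive degree, and the theorem follows from Lemma \ref{lemma:flat}(1). Let $n=2m$. Then $H^*(BK;\bfQ)/I$ is spanned by $1$ and the Euler class $e$. By Lemma \ref{lemma:flat}(3), it is enough to find a flat class of Euler number one. Theorem \ref{theorem:dual} supplies one of Euler number $\chi(S^n)=2$, so it remains to find one of odd Euler number. We will obtain it from a lattice with torsion.

\begin{lemma}\label{lemma:action}
There is a closed, connected, oriented hyperbolic $2m$--manifold $M$ with $\chi(M)\equiv2\pmod4$ on which $(\bfZ/2)^{2m}$ acts faithfully by orientation-preserving isometries.
\end{lemma}

\begin{proof}
Let $\bfG$ be the spin group over $k_0$ of the quadratic form
\[ f=x_1^2+\dots+x_{2m}^2-\tfrac{1+\sqrt5}{2}\,x_0^2. \]
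This form has signature $(2m,1)$ at one real place and is definite at the other. It is unimodular, so $\bfG$ is reductive over $\mathcal O_{k_0}[1/2]$. Form $\Lambda$ as in \S\ref{section:volume}, with $S$ consisting of the unique dyadic place $v$. Let $w$ be a place above $11$, so that $\bfF_w=\bfF_{11}$. By strong approximation, $\Lambda\to\bfG(\bfF_w)=\Spin(2m+1,\bfF_{11})$ is onto. Its kernel $\Lambda'$ is torsion-free, and we put $M=\Lambda'\backslash\bfH^{2m}$. The degrees of $\bfG$ are $2,4,\dots,2m$, so \eqref{equation:volume} becomes
\[ \abs{\chi(M)}=2\cdot\frac{A_v}{B_v}\cdot11^{m^2}\prod_{i=1}^m(11^{2i}-1)\,Z_{2i}(k_0). \]
The integers $A_v$ and $B_v$ are odd, and $v_2(11^{2i}-1)=3+v_2(i)$. Lemma \ref{lemma:two} therefore gives $v_2(\chi(M))=1$.

The center $\{\pm1\}$ of $\bfG$ lies in every parahoric subgroup, hence in $\Lambda$, and it is the kernel of the action of $\Lambda$ on $\bfH^{2m}$. It follows that
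\[ \Lambda/\{\pm1\}\Lambda'=\Spin(2m+1,\bfF_{11})/\{\pm1\} \]
acts faithfully on $M$, preserving orientation. This group is the kernel of the spinor norm on the special orthogonal group of $f$ over $\bfF_{11}$. Since $2m+1$ is odd, the reduction of $f$ is similar to a sum of squares. The diagonal sign changes of determinant one for a sum of squares have trivial spinor norm, and they form a copy of $(\bfZ/2)^{2m}$.
\end{proof}

Let $M$ and $E=(\bfZ/2)^{2m}$ be as in Lemma \ref{lemma:action}, and let $\Gamma<G$ be the group of all lifts of elements of $E$ to $\bfH^{2m}$. Then $B\Gamma$ is the Borel construction of the action, so there is an oriented bundle
\[ M\longrightarrow B\Gamma\xrightarrow{\ \pi\ }BE. \]
Suppose, for a contradiction, that $e$ takes only even values on $H_{2m}(B\Gamma)$. By the universal coefficient theorem, some $b\in H^{2m}(B\Gamma;\bfZ)$ satisfies $\pair bx=\frac12\pair ex$ for all $x\in H_{2m}(B\Gamma)$. In particular $\pair b{[M]}=\pm\chi(M)/2$ is odd. Integration along the fiber then sends $\pi^*c\cup b$ to $c$ for every $c\in H^*(BE;\bfF_2)$. Thus $\pi^*$ is injective with $\bfF_2$ coefficients. By Borel's localization theorem (see \cite[Ch.~IV, \S1]{Hsiang}), the group $E$ has a fixed point in $M$. As the action is faithful and isometric, $E$ embeds in $\SO(2m)$. This is impossible, because an elementary abelian $2$--subgroup of $\SO(2m)$ is diagonalizable and so has rank at most $2m-1$. Hence some class in $H_{2m}(B\Gamma)$ has odd Euler number, and the theorem follows. \qed

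\section{Final Remarks}

The results above concern the cokernel of $\eta_*$. They say nothing about its kernel, and so they do not prove the Friedlander--Milnor conjecture. They are also incomplete at the torsion primes. In general we show only that $\Flat_*(G)$ contains the torsion classes and, in equal rank, the cap products $b\cap j_*[X_u]$. For $\SO_0(2m,1)$ these do not generate $\Adm_*(G)$, which is why a second argument was needed there.

Our flat bundles live over cycles. By the solution of Steenrod's problem (see \cite{CF}), a class of degree $i$ is represented by a closed oriented manifold after multiplication by an odd integer whose prime factors are at most $i/2$. The theorems therefore hold for flat bundles over closed manifolds once these primes are inverted. For instance, there is a closed oriented $12$--manifold carrying a flat $\SO_0(12,1)$--bundle whose Euler number is prime to $691$. The proof gives no control over the geometry of this manifold. These points suggest the following questions.

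\medskip
\textbf{Question 1.} Let $G$ be a connected linear semisimple Lie group.
\begin{itemize}
\item[(1)] Does $\Flat_*(G)=\Adm_*(G)$ hold at the torsion primes of $U$?
\item[(2)] If $\rank G=\rank K$, is the bundle $U\times_KG\to X_u$ oriented bordant to a flat $G$--bundle?
\item[(3)] Given an even $n$ and an odd prime $p$, is there a closed hyperbolic $n$--manifold whose Euler characteristic is prime to $p$?
\end{itemize}

\end{document}
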